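# Quantum limits on quotients of SL(n,ℝ)/SO(n) are almost entirely Haar in large rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every quantum limit in a regular direction, on every compact quotient of $SL_n(\mathbb R)/SO(n)$ with $n\ge3$, has a Haar component. Its weight is at least $1-O((\log n)^2/n)$, and is exponentially close to $1$ for lattices coming from division algebras. No Hecke operators are used. We also prove the Anantharaman–Nonnenmacher half-entropy conjecture for these quantum limits. The main tool is an exact orthogonality relation between ergodic components at the Ehrenfest time.

## 1. Results

Let $G=SL_n(\mathbb R)$ and $K=SO(n)$. Let $A=\exp\mathfrak a$ be the positive diagonal subgroup and $M$ the group of diagonal matrices in $K$. Let $\Gamma<G$ be a lattice, and let $Y=\Gamma\backslash G$ carry the Haar probability measure $m_Y$.

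Consider normalized joint eigenfunctions $\psi_h\in L^2(Y/K)$ of the invariant differential operators, where $h\to0$ along a sequence. We assume their spectral parameters are $\mathrm i\nu_h/h$, where $\nu_h\in\mathfrak a^*$ converges to a **regular** element $\nu$, that is, $\nu_i\ne\nu_j$ for $i\neq j$.

Along a subsequence the Wigner distributions converge to a measure on an energy layer isomorphic to $Y/M$; see [HHS, SV1, AS]. We regard it as an $M$-invariant measure $\mu$ on $Y$ and call it a **regular quantum limit**. It is characterized by
$$\langle B_h\psi_h,\psi_h\rangle\longrightarrow\int b\,d\mu .\tag{1.1}$$
Here $B_h$ is any semiclassical differential operator on $Y/K$ with compactly supported coefficients, and $b(\Gamma g)$ is its principal symbol at the covector $g\cdot\nu$. These functions $b$ are dense in $C_0(Y/M)$.

The measure $\mu$ is $A$-invariant, so
$$\mu=w\,m_Y+\mu_{\rm sing},\qquad \mu_{\rm sing}\perp m_Y .$$
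If $Y$ is compact, then $w=1-\mu_{\rm sing}(Y)$. Quantum unique ergodicity (QUE) predicts $w=1$. This problem motivates the higher rank Patterson–Sullivan distributions of Hansen, Hilgert and Schröder [HHS].

### Previous results

For cocompact $\Gamma$, Anantharaman and Silberman [AS] proved the following.

* If $n=3$, then $w\ge1/4$.
* If $n=4$, then either $w>0$ or $\mu$ has one specific exceptional form. For general lattices with $n\ge5$ they obtain no Haar component.
* If $n\ge 3$ and $\Gamma$ is associated to a division algebra over $\mathbb Q$, then $w\ge(\frac{n+1}2-t)/(n-t)$, where $t$ is the largest proper divisor of $n$. This bound is $1/2$ for prime $n$, is $1/n$ for even $n$, and never exceeds $1/2$.
* For $a\in\mathfrak a$, the entropy satisfies $h_\mu(e^a)\ge\sum_{i<j}(|a_i-a_j|-\frac12\|a\|)^+$, where $\|a\|=\max_{i,j}(a_i-a_j)$.

Anantharaman and Nonnenmacher [AN] conjectured that the entropy is at least half the Haar entropy. This is left open in [AS].

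To my knowledge these have remained the best bounds without Hecke operators. See the account of Rivière and Wolf [RW], who obtain the weight $1/2$ for commuting quantum cat maps. For Hecke eigenfunctions on division algebras of prime degree, Silberman and Venkatesh [SV2] proved $w=1$.

### New results

**Theorem A.** There is an absolute constant $C$ such that for every $n\ge3$, every lattice $\Gamma$ and every regular quantum limit,
$$\mu_{\rm sing}(Y)\le\min\Big\{1-2^{1-n},\ C\,\frac{(\log n)^2}{n}\Big\}.$$

Thus, on compact quotients, $\mu\ge c\,m_Y$ for an absolute constant $c>0$. In particular $\mu$ has full support. Moreover the total variation distance from $\mu$ to $m_Y$ tends to zero as $n\to\infty$, uniformly in the lattice and in the eigenfunctions.

**Theorem B.** Let $n\ge3$. Suppose that $\Gamma$ is associated to a division algebra over $\mathbb Q$, or that $\Gamma=SL_n(\mathbb Z)$. Then every regular quantum limit satisfies
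$$\mu_{\rm sing}(Y)\le\min\{1/2,\ n^2\,2^{-\lfloor n/48\rfloor}\}.$$
For odd $n$ we also have $\mu_{\rm sing}(Y)\le1/n$, and for prime $n$ we have $\mu_{\rm sing}(Y)\le\binom{n}{\lfloor n/2\rfloor}^{-1}$.

For division algebras of degree $3,5,7$ this gives $w\ge 2/3,\ 9/10,\ 34/35$ respectively.

In the next theorem, $s_{ij}(x)\in[0,1]$ is the dimension along the $(i,j)$ root subgroup of the ergodic component of $x$; see §2.

**Theorem C.** Let $n\ge2$, let $\Gamma$ be cocompact, and let $\mu$ be a regular quantum limit. For $i\ne j$ and $s\in[0,1]$,
$$\mu\{s_{ij}\le s\}\le\mu\{s_{ij}\ge1-s\}.$$
Consequently, for every $a\in\mathfrak a$,
$$h_\mu(e^a)\ \ge\ \tfrac12\sum_{i<j}|a_i-a_j|\ =\ \tfrac12h_{m_Y}(e^a).$$

For $n=2$ the entropy bound is due to [AN]. The first inequality says more: on a compact hyperbolic surface, the zero-entropy part of a quantum limit weighs at most as much as its Liouville component. Such statements were known for two-dimensional cat maps [FN, B].

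These theorems do not prove QUE for any fixed $n$. They say nothing about singular directions, or about escape of mass when $Y$ is not compact.

### Method

We construct a Hilbert space with a unitary action $U$ of $\mathfrak a$, which records the quantum evolution on the time scale $\log(1/h)$. Each $A$-invariant set $Z$ gives a vector $\xi(Z)$. Theorem 5.1 shows that if $\|a\|=a_i-a_j=1$, and if $Z$ and $Z'$ are thin in the single direction $(i,j)$, then $U(a)\xi(Z)\perp\xi(Z')$. In rank one this yields two orthogonal vectors, hence the constant $1/2$. In higher rank it yields many.

Lifting through vectors in the principal series, and using the centre of the enveloping algebra, goes back to Wolpert, Lindenstrauss and [SV1]; see also [NV]. The tensor factorization in §4 is analogous to the prequantum one of Faure and Tsujii [FT].

**Notation.** We write $[n]=\{1,\dots,n\}$ and identify $\mathfrak a$ with $\mathbb R^n/\mathbb R(1,\dots,1)$. Thus $\mathbf 1_S\in\mathfrak a$ for $S\subset[n]$. The matrix units are $e_{ij}$. The space of matrices with zero diagonal is $\mathfrak q$, and its strictly lower triangular subspace is $\bar{\mathfrak n}$. We put $d=\dim\bar{\mathfrak n}=\dim K$. Elements of $\mathfrak a^*$ are extended by zero on $\mathfrak q$. Finally, $R(g)f(x)=f(xg)$.

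## 2. Input from measure rigidity

Let $\mu$ be a finite $A$-invariant measure on $Y$. Let $\mu_x^{ij}$ be its leafwise measures along the orbits $t\mapsto x\exp(te_{ij})$. These are Radon measures on $\mathbb R$, with $0$ in their support, normalized by $\mu^{ij}_x[-1,1]=1$. We use the following published facts; see [EK], [EKL, §§2–3] and [EL, §§6–9].

**(R1)** If $x$ and $x'=x\exp(te_{ij})$ lie in a certain conull set, then $\mu^{ij}_{x'}$ is proportional to $\mu_x^{ij}(\,\cdot+t)$. If $a_i=a_j$, then $\mu^{ij}_{xe^a}=\mu_x^{ij}$ almost everywhere.

**(R2)** The limit $s_{ij}(x)=\lim_{r\to0}\log\mu_x^{ij}[-r,r]/\log r\in[0,1]$ exists almost everywhere and depends only on the $A$-ergodic component of $x$. It equals $1$ exactly when that component is invariant under $\exp(\mathbb Re_{ij})$. Moreover $s_{ij}=s_{ji}$, and
$$h_\mu(e^a)=\sum_{i<j}|a_i-a_j|\int s_{ij}\,d\mu .$$

**(R3)** If $i,j,k$ are distinct and $s_{ij}(x),s_{jk}(x)>0$, then $s_{ik}(x)=1$.

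Write $i\sim_xj$ if $i=j$ or $s_{ij}(x)>0$. By (R2) and (R3) this is an equivalence relation. For $n\ge3$ it has a single class exactly when the component of $x$ is $m_Y$. Hence, for $n\ge 3$,
$$\mu_{\rm sing}(Y)=\mu(N),\qquad N=\{x:\ \sim_x\text{ has at least two classes}\}.\tag{2.1}$$

**(R4)** For the lattices in Theorem B, all classes of $\sim_x$ have the same size. Indeed, a component with some $s_{ij}>0$ is the invariant measure on a closed orbit of a group conjugate, by a permutation, to the identity component of $S(GL_t(\mathbb R)^{n/t})$. See [EKL, Theorem 1.3] and [LW] for $SL_n(\mathbb Z)$, and [AS, §6] for division algebras.

The next lemma is a form of the product structure of Einsiedler and Katok.

**Lemma 2.1.** Let $I,J\subset[n]$ be disjoint, let $(i,j)\in I\times J$, and put $\mathfrak u=\operatorname{span}\{e_{kl}:k\in I,\ l\in J\}$. Suppose $s_{ij}<s$ on a Borel set $Z$, and let $\varepsilon>0$. There are a compact set $F\subset Z$ with $\mu(Z\setminus F)<\varepsilon$ and a constant $C_F$ such that, for all $y\in Y$ and $0<r\le1$, the $r$-neighbourhood of
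$$\{X_{ij}:\ X\in\mathfrak u,\ |X|_\infty\le1,\ ye^{-X}\in F\}\subset\mathbb R$$
has Lebesgue measure at most $C_Fr^{1-s}$.

*Proof.* Write $\mu_x=\mu_x^{ij}$ and put $a=\mathbf 1_{I\setminus\{i\}}-\mathbf 1_{J\setminus\{j\}}$. Then $a_i=a_j$, and $\operatorname{Ad}(e^{-ma})X\to X_{ij}e_{ij}$ as $m\to\infty$ for $X\in\mathfrak u$.

By Lusin's theorem, choose a compact subset $F_0$ of the conull set in (R1) on which $x\mapsto\mu_x$ is continuous, with $\mu(Y\setminus F_0)<\varepsilon/4$. By Birkhoff's theorem, (R1) and (R2), we can choose a compact $F\subset Z$ with $\mu(Z\setminus F)<\varepsilon$, and $c>0$, such that for $x\in F$:

* $xe^{ma}\in F_0$ for a set of $m\in\mathbb N$ of density greater than $1/2$;
* $\mu_{xe^{ma}}=\mu_x$ for all $m\in\mathbb N$;
* $\mu_x[-r,r]\ge cr^s\mu_x[-3,3]$ for $0<r\le1$.

Suppose $x$ and $x'=xe^X$ lie in $F$, with $X\in\mathfrak u$. Their orbits visit $F_0$ simultaneously infinitely often. Along a subsequence of these times they converge to points $z$ and $z\exp(X_{ij}e_{ij})$ of $F_0$, whose leafwise measures are $\mu_x$ and $\mu_{x'}$. So $\mu_{x'}$ is proportional to $\mu_x(\,\cdot+t)$, where $t=X_{ij}$. If $|t|\le2$, it follows that
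$$\mu_x[t-r,t+r]\ge cr^s\mu_x[t-3,t+3]\ge cr^s .$$
Also $\mu_x[-3,3]\le1/c$. For fixed $x\in F$, a set of such $t$ with mutual distances greater than $2r$ therefore has at most $c^{-2}r^{-s}$ elements.

If the set in the statement is nonempty, apply this with $x$ one of the points $ye^{-X}\in F$. We obtain $C_F=6c^{-2}$. ∎

## 3. Wave packets and their propagation

The eigenfunction $\psi_h$ generates a copy $\pi_h\subset L^2(Y)$ of the irreducible unitary spherical principal series with parameter $\mathrm i\nu_h/h$ (cf. [HHS, §3]). In the induced model, vectors are functions on $G$ satisfying
$$u(gman')=e^{-(\mathrm i\nu_h/h+\rho)(\log a)}u(g)$$
for $m\in M$, $a\in A$ and $n'$ upper unipotent. Here $\rho$ is the half sum of the positive roots. Restriction to $1+\bar{\mathfrak n}$ identifies this model with $L^2(\bar{\mathfrak n})$.

Define an isometry $V_h:L^2(\bar{\mathfrak n})\to\pi_h\subset L^2(Y)$ by letting $V_h\varphi$ be the vector with
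$$u(1+h^{1/2}z)=h^{-d/4}\varphi(z).$$
If $\varphi\in C_c^\infty(\bar{\mathfrak n})$, then $V_h\varphi$ is a smooth vector. Let $X\in\mathfrak g$, and put $\bar n=1+h^{1/2}z$ and $X'=\bar n^{-1}X\bar n=X+h^{1/2}[X,z]+O(h)$. Differentiating the action gives
$$XV_h\varphi=V_h\Big(-h^{-1/2}\partial_{\bar nX'_-}\varphi+(\mathrm i\nu_h/h+\rho)(X')\,\varphi\Big),$$
where the subscript $-$ denotes the strictly lower triangular part. In particular,
$$\big(hX/\mathrm i-\nu_h(X)\big)V_h\varphi=h^{1/2}V_h\varphi'_h,\qquad\text{with $\varphi_h'$ bounded in } C_c^\infty(\bar{\mathfrak n}).\tag{3.1}$$

For $X\in\mathfrak q$, the same formula shows that the coefficients of $V_h^{-1}h^{1/2}XV_h$ converge locally uniformly to those of $-\partial_{X_-}+\mathrm i\nu([X,z])$. Let $\omega(X)$ be the exponential of this last operator. It preserves $C_c^\infty$. Since $\nu$ is regular, $\nu([\cdot,\cdot])$ is a symplectic form on $\mathfrak q$, and $\omega$ is the irreducible Schrödinger representation of the associated Weyl relations. Duhamel's formula gives
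$$\|R(\exp h^{1/2}X)V_h\varphi-V_h\omega(X)\varphi\|\to0\qquad(X\in\mathfrak q).\tag{3.2}$$

For $g\in MA$, the induced model gives
$$R(g)V_h=c_{g,h}V_h\delta_g,\qquad |c_{g,h}|=1,\tag{3.3}$$
where $\delta_g$ is the unitary change of variables $z\mapsto g^{-1}zg$. It does not depend on $h$.

For a polynomial $p$ on $\mathfrak g^*$, let $\operatorname{Op}(p)$ be its symmetrized quantization, determined by $\operatorname{Op}(X^m)=(hX/\mathrm i)^m$ for $X\in\mathfrak g$. By (3.1),
$$\operatorname{Op}(p)V_h\varphi=p(\nu_h)V_h\varphi+O(h^{1/2}).\tag{3.4}$$

By the Vandermonde determinant, the differentials at $\nu_h$ of the invariant polynomials $\operatorname{tr}\zeta^k$, $2\le k\le n$, form a basis of $\mathfrak a$. For $a\in\mathfrak a$, let $p_a$ be the linear combination of these polynomials with $dp_a(\nu_h)=a$. Its coefficients are linear in $a$ and bounded in $h$.

The operator $\operatorname{Op}(p_a)$ is central and symmetric, so it acts by a real scalar in each irreducible unitary representation. Let $\lambda_a$ be its value on $\pi_h$. By the decomposition of $L^2(Y)$ into irreducibles,
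$$U_h(a)=\exp\big(\tfrac{\mathrm i}h(\operatorname{Op}(p_a)-\lambda_a)\big)$$
is a unitary representation of $\mathfrak a$ on $L^2(Y)$. It commutes with $R(G)$ and is the identity on $\pi_h$.

Let $\bar Y=Y\sqcup\{\infty\}$ be the one-point compactification, with $G$ fixing $\infty$. The algebra $\mathcal D=\mathbb C+C_c^\infty(Y)$ is dense in $C(\bar Y)$.

**Lemma 3.1.** For $f\in\mathcal D$, $\varphi\in C_c^\infty(\bar{\mathfrak n})$ and $e^{\|a\|}\le h^{-1/2}$,
$$\big\|U_h(a)(f\,V_h\varphi)-(R(e^a)f)\,V_h\varphi\big\|\le C_{f,\varphi}\,h^{1/2}e^{\|a\|}.$$

*Proof.* We treat the element $ta$, where $\|a\|=1$ and $1\le e^t\le h^{-1/2}$. Put $v=V_h\varphi$ and $f_t=R(e^{ta})f$. The derivatives of order $m$ of $f_t$ are $O(e^{mt})$. In linear coordinates $\zeta$ on $\mathfrak g^*$ we have the Leibniz rule
$$\operatorname{Op}(p)(f_tv)=\sum_\gamma\frac1{\gamma!}\,\big(\operatorname{Op}(\zeta^\gamma)f_t\big)\big(\operatorname{Op}(\partial^\gamma p)v\big).$$
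For $p=X^m$ this is the usual Leibniz rule, and such powers span all polynomials.

Take $p=p_a$. The term $\gamma=0$ is $\lambda_af_tv$. By (3.4), the terms with $|\gamma|=1$ sum to $(h/\mathrm i)(\partial_tf_t)v+O(h^{3/2}e^t)$. A term with $|\gamma|=m\ge2$ is $O(h^me^{mt})=O(h^{3/2}e^t)$. Hence
$$\Big\|\frac d{dt}\,U_h(-ta)(f_tv)\Big\|=O(h^{1/2}e^t).$$
Integrating in $t$ proves the lemma. ∎

Put $T=\log(1/h)$. Let $\|a\|\le1/2$ and fix $t\ge0$. Applying Lemma 3.1 to $-ta$ and to $(T-t)a$ gives
$$\limsup_{h\to0}\big\|U_h(Ta)\big((R(e^{-ta})f)V_h\varphi\big)-(R(e^{(T-t)a})f)V_h\varphi\big\|\le C_{f,\varphi}\,e^{-t/2}.\tag{3.5}$$

## 4. The scaling limit

Fix a nonprincipal ultrafilter on the sequence of $h$'s. Let $\mathcal U$ be the Hilbert space ultrapower of $L^2(Y)$. Its elements are classes $[u_h]$ of bounded sequences, and inner products are limits along the ultrafilter. Uniformly bounded sequences of operators act on $\mathcal U$. Define
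$$W(X)=[R(\exp h^{1/2}X)]\quad(X\in\mathfrak q),\qquad \widetilde U(a)=[U_h(Ta)]\quad(a\in\mathfrak a),$$
$$\mathcal M_a(f)=[\text{multiplication by }R(e^{Ta})f]\qquad(f\in C(\bar Y),\ \|a\|\le\tfrac12).$$
All the operators $\mathcal M_a(f)$ commute with one another. Since $h^{1/2}\operatorname{Ad}(e^{-Ta})e_{kl}=h^{1/2+a_k-a_l}e_{kl}$, uniform continuity of $f$ gives
$$W(X)\mathcal M_a(f)W(X)^{-1}=\mathcal M_a\big(R(\exp X_a)f\big).\tag{4.1}$$
Here $X_a$ keeps the entries $X_{kl}$ with $a_l-a_k=1/2$ and has all other entries zero.

Let $\mathcal H_0$ be the closed subspace of those $u\in\mathcal U$ such that $[R(\exp hX_h)]u=e^{\mathrm i\nu(X)}u$ whenever $X_h\to X$ in $\mathfrak g$. It is preserved by all three families of operators:

* $\widetilde U$ commutes with the translations;
* conjugation by $\exp(h^{1/2}X')$ does not change the limit of $X_h$;
* $\mathcal M_a(f)$ commutes with $[R(\exp hX_h)]$, because $h\operatorname{Ad}(e^{-Ta})X_h\to0$.

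On $\mathcal H_0$, the Baker–Campbell–Hausdorff formula gives the Weyl relations
$$W(X)W(X')=e^{\mathrm i\nu([X,X'])/2}\,W(X+X').$$
Let $\mathcal H\subset\mathcal H_0$ be the closed subspace of vectors $u$ for which $X\mapsto W(X)u$ is continuous. It is again preserved by $W$, by $\widetilde U$ and, thanks to (4.1), by $\mathcal M_a$.

By (3.1) and (3.2), the isometry $\varphi\mapsto[V_h\varphi]$ maps into $\mathcal H$ and intertwines $\omega$ with $W$. Also $\widetilde U(a)$ and $\mathcal M_0(f)$ commute with $W$. The Stone–von Neumann theorem and Schur's lemma therefore give
$$\mathcal H=\mathcal K\otimes L^2(\bar{\mathfrak n}),\quad W=1\otimes\omega,\quad [V_h\varphi]=\Omega\otimes\varphi,\quad \widetilde U(a)=U(a)\otimes1,\quad\mathcal M_0(f)=E(f)\otimes1 .$$
Here $\Omega\in\mathcal K$ is a unit vector, $U$ is a unitary representation of the abstract group $\mathfrak a$ fixing $\Omega$, and $E$ is a representation of $C(\bar Y)$. We extend $E$ to bounded Borel functions by the spectral theorem.

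Define a probability measure on $\bar Y$ by $\mu_0(f)=\langle E(f)\Omega,\Omega\rangle$. It is the limit of $|V_h\varphi|^2m_Y$ along the ultrafilter for *every* unit vector $\varphi$. By (3.3) it is $MA$-invariant.

**Lemma 4.1.** The restriction of $\mu_0$ to $Y$ is $\mu$.

*Proof.* Let $\varphi\in C_c^\infty$ be a nonnegative $M$-invariant unit vector supported near $0$, and put $v=V_h\varphi$. In the induced model $\psi_h$ is a constant of fixed modulus times $e^{-(\mathrm i\nu_h/h+\rho)H(\cdot)}$, where the Iwasawa projection satisfies $H(1+z)=O(|z|^2)$. So if the support of $\varphi$ is small enough, $c_h=\langle v,\psi_h\rangle$ satisfies $|c_h|\asymp h^{d/4}$. Also $\int_KR(k)v\,dk=c_h\psi_h$.

Let $B_h$ and $b$ be as in (1.1). On $K$-invariant functions, $B_h$ agrees with a finite sum of terms $h^mf\operatorname{Op}(p)$ with $m\ge0$ and $f\in\mathcal D$. The function $b$ is the sum of $f\,p(\nu)$ over the terms with $m=0$. Let $B$ be this sum of operators minus $\mu_0(b)$. Since $B\psi_h$ is $K$-invariant,
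$$|c_h|^2\langle B\psi_h,\psi_h\rangle=\int_{K/M}\langle BR(k)v,v\rangle\,dk.\tag{4.2}$$

By regularity, for each $k$ there is a unit $X\in\mathfrak g$ such that $\alpha=\nu_h(X)$ and $\beta=\nu_h(\operatorname{Ad}(k^{-1})X)$ satisfy $|\alpha-\beta|\ge c\operatorname{dist}(k,M)$. Put $D=hX/\mathrm i$. Each commutator of $D$ with $B$ gains a factor $h$. So (3.1) gives, uniformly in $k$,
$$\|(D-\alpha)^mv\|+\|(D-\beta)^mBR(k)v\|=O_m(h^{m/2}).$$
Expand $(\alpha-\beta)^{d+1}=((D-\beta)-(D-\alpha))^{d+1}$ and use the symmetry of $D$. This yields
$$|\langle BR(k)v,v\rangle|\le C\big(1+h^{-1/2}\operatorname{dist}(k,M)\big)^{-d-1}.$$
Thus the region $\operatorname{dist}(k,M)>Lh^{1/2}$ contributes $O(h^{d/2}/L)$ to (4.2).

In the remaining region write $k=\exp(h^{1/2}X)$, with $X$ in a bounded subset of $\mathfrak{so}(n)\subset\mathfrak q$. The integrand is equicontinuous in $X$. By (3.2) and (3.4), its limit along the ultrafilter is
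$$\big\langle(E(b)-\mu_0(b))\Omega,\Omega\big\rangle\,\langle\omega(X)\varphi,\varphi\rangle=0 .$$
Divide (4.2) by $|c_h|^2$, pass to the limit, and let $L\to\infty$. We get $\mu(b)=\mu_0(b)$. Both measures are $M$-invariant, so they agree on $Y$. ∎

For a Borel set $Z\subset Y$ put $\xi(Z)=E(1_Z)\Omega$. Then
$$\langle\xi(Z),\xi(Z')\rangle=\mu(Z\cap Z'),\qquad\langle U(a)\xi(Z),\Omega\rangle=\mu(Z).$$
It follows that
$$\text{if the vectors }U(a_r)\xi(Z_r)\text{ are pairwise orthogonal, then }\sum_r\mu(Z_r)\le1.\tag{4.3}$$
Indeed, their sum $\eta$ satisfies $\sum_r\mu(Z_r)=\|\eta\|^2=\langle\eta,\Omega\rangle\le\|\eta\|$.

**Lemma 4.2.** There is a probability space containing an event $Z^a$ for each $A$-invariant Borel set $Z\subset Y$ and each $\|a\|\le1/2$, such that
$$\mathbb P(Z^a\cap Z'^{\,a'})=\langle U(a)\xi(Z),U(a')\xi(Z')\rangle .$$

*Proof.* Fix a unit vector $\varphi\in C_c^\infty$. The commutative $C^*$-algebra of bounded sequences in $C(\bar Y)$ acts on $\mathcal U$ by multiplication. By Gelfand's theorem, the cyclic subspace of $\Omega\otimes\varphi$ is $L^2(\mathbb P)$ for a probability measure $\mathbb P$, and $\Omega\otimes\varphi$ corresponds to the function $1$.

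Choose $f\in\mathcal D$ with $0\le f\le1$ and $\|f-1_Z\|_{L^2(\mu_0)}<\varepsilon$. By invariance, $R(e^{-ta})f$ satisfies the same bound. By (3.5), the vector $U(a)\xi(Z)\otimes\varphi$ is within $\varepsilon+C_{f,\varphi}e^{-t/2}$ of a $[0,1]$-valued element of $L^2(\mathbb P)$.

Letting $t\to\infty$ and then $\varepsilon\to0$, we see that it is itself a $[0,1]$-valued function $g\in L^2(\mathbb P)$. Since $\int g=\mu(Z)=\int g^2$, it is the indicator of an event, which we call $Z^a$. ∎

## 5. The orthogonality theorem

**Theorem 5.1.** Suppose $\|a\|=a_i-a_j=1$. Let $Z,Z'\subset Y$ be $A$-invariant Borel sets with $s_{ij}\le s$ on $Z$ and $s_{ij}\le s'$ on $Z'$, where $s+s'<1$. Then
$$\langle U(a)\xi(Z),\xi(Z')\rangle=0 .$$

We first set up notation. Let $I\ni i$ and $J\ni j$ be the sets of indices at which $a$ is largest and smallest. Put
$$\mathfrak u^+=\operatorname{span}\{e_{kl}:k\in I,\ l\in J\},$$
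and let $\mathfrak u^-$ be its transpose. Both are abelian. Let $X^\pm$ denote the projections of $X\in\mathfrak q$ to them.

For $k>l$ define self-adjoint operators on $L^2(\bar{\mathfrak n})$, and hence on $\mathcal H$, by
$$Q_{kl}=-z_{kl},\qquad Q_{lk}=\frac{\mathrm i}{\nu_l-\nu_k}\frac{\partial}{\partial z_{kl}} .$$
For all $k\ne l$, the operator $Q_{kl}$ is a multiple of the generator of $t\mapsto W(te_{lk})$, and
$$W(X)Q_{kl}W(X)^{-1}=Q_{kl}+X_{kl}.\tag{5.1}$$
The entries of $Q$ in the positions of $\mathfrak u^-$ commute. We regard them as one $\mathfrak u^-$-valued observable $Q^-$, and define $Q^+$ in the same way.

Write $f(y_\pm)=\mathcal M_{\pm a/2}(f)$. Thus $y_+$ and $y_-$ are commuting $\bar Y$-valued observables, that is, commuting projection-valued measures. By (4.1), conjugation by $W(X)$ replaces $y_+$ by $y_+\exp X^-$ and $y_-$ by $y_-\exp X^+$. In particular $y_+$ commutes with $Q^-$, and $y_-$ commutes with $Q^+$. Joint functional calculus defines
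$$E_+(f)=f\big(y_+\exp(-Q^-)\big),\qquad E_-(f)=f\big(y_-\exp(-Q^+)\big).$$

**Lemma 5.2.** For every bounded Borel function $f$ on $\bar Y$ and every $\varphi\in L^2(\bar{\mathfrak n})$,
$$\big(U(\pm a/2)E(f)\Omega\big)\otimes\varphi=E_\pm(f)(\Omega\otimes\varphi).$$

*Proof.* We treat the upper sign. Replacing $a$ by $-a$ gives the other.

By (4.1) and (5.1), $E_+(f)$ commutes with $W$, so it acts on the factor $\mathcal K$ only. The norm of the difference of the two sides is therefore the same for all unit vectors $\varphi$.

First let $f\in\mathcal D$. Fix a unit vector $\varphi\in C_c^\infty$ and put $\varphi_t=\delta_{\exp(ta/2)}\varphi$. Take (3.5) with $a/2$ in place of $a$, apply $R(e^{ta/2})$, and use (3.3). This gives
$$\big\|\big(U(a/2)E(f)\Omega\big)\otimes\varphi_t-f(y_+)(\Omega\otimes\varphi_t)\big\|\le Ce^{-t/2}.$$
For $X\in\mathfrak u^+$ we have $\langle\omega(X)\varphi_t,\varphi_t\rangle=\langle\omega(e^{-t/2}X)\varphi,\varphi\rangle\to1$ as $t\to\infty$. So the distribution of $Q^-$ in the state $\Omega\otimes\varphi_t$ tends to the point mass at $0$. By uniform continuity of $f$,
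$$\|(f(y_+)-E_+(f))(\Omega\otimes\varphi_t)\|\to0 .$$
This proves the identity for $f\in\mathcal D$.

Pairing the identity with $\Omega\otimes\varphi$ shows that the spectral measure of $E_+$ in this state is $\mu_0$. Both sides are therefore isometric in $f\in L^2(\mu_0)$, and the general case follows by density. ∎

*Proof of Theorem 5.1.* The idea is that $y_+$ confines $Q_{ji}$ to a thin set and $y_-$ confines $Q_{ij}$ to a thin set. As $y_+$ and $y_-$ commute, this conflicts with the uncertainty principle. To make this precise we copy $Q_{ji}$ and $Q_{ij}$ to an auxiliary variable, using an Einstein–Podolsky–Rosen state.

**Step 1: thin sets.** Increase $s,s'$ slightly, so that the bounds on $s_{ij}=s_{ji}$ are strict and still $s+s'<1$. Fix $\varepsilon>0$. Lemma 2.1 gives a compact $F\subset Z$ for $\mathfrak u^-$ and the entry $(j,i)$, and a compact $F'\subset Z'$ for $\mathfrak u^+$ and the entry $(i,j)$.

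Let $\Lambda,\sigma\ge1$ and $e^\tau=\Lambda\sigma$. Put
$$F_+=Fe^{\tau a},\qquad F_-=F'e^{-\tau a},\qquad\eta_\pm=U(\pm a/2)\xi(F_\pm).$$
By the invariance of $\mu$, $Z$ and $Z'$,
$$\big|\langle U(a)\xi(Z),\xi(Z')\rangle-\langle\eta_+,\eta_-\rangle\big|\le2\sqrt\varepsilon.\tag{5.2}$$

For $y\in\bar Y$, let $S_+(y)\subset\mathbb R$ be the closed $\Lambda/\sigma$-neighbourhood of
$$\{X_{ji}:\ X\in\mathfrak u^-,\ |X|_\infty\le\Lambda\sigma,\ ye^{-X}\in F_+\}.$$
Define $S_-(y)$ in the same way using $X_{ij}$, $\mathfrak u^+$ and $F_-$. The sets $\{(y,t):t\in S_\pm(y)\}$ are compact.

For $X\in\mathfrak u^-$, the condition $ye^{-X}\in F_+$ is equivalent to $ye^{-\tau a}\exp(-e^{-\tau}X)\in F$, and similarly for $F_-$. Lemma 2.1 with $r=\sigma^{-2}$ gives, for every $y$,
$$|S_+(y)|\le C_F\Lambda\sigma^{2s-1},\qquad|S_-(y)|\le C_{F'}\Lambda\sigma^{2s'-1}.\tag{5.3}$$

**Step 2: the auxiliary variable.** Write $\{i,j\}=\{k,l\}$ with $k>l$, and put $t=z_{kl}$. On a new copy of $L^2(\mathbb R)$, with variable $t'$, define
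$$Q'_{kl}=-t',\qquad Q'_{lk}=-\frac{\mathrm i}{\nu_l-\nu_k}\frac{\partial}{\partial t'}.$$
Fix smooth compactly supported unit vectors $\chi$ in one variable and $\varphi_0$ in the coordinates of $z$ other than $t$. Put
$$\Phi=\sqrt2\,\chi\big(\sigma(t-t')\big)\,\chi\big((t+t')/\sigma\big)\,\varphi_0\ \in\ L^2(\bar{\mathfrak n})\otimes L^2(\mathbb R).$$
This is a unit vector. Direct calculation gives
$$\|(Q_{ij}-Q'_{ij})\Phi\|+\|(Q_{ji}-Q'_{ji})\Phi\|\le C/\sigma,\qquad\|Q_{pq}\Phi\|\le C\sigma\quad(p\ne q).\tag{5.4}$$

On $\mathcal H\otimes L^2(\mathbb R)$ consider the projections
$$\Pi_+=\mathbf 1\{Q'_{ji}\in S_+(y_+)\},\qquad\Pi_-=\mathbf 1\{Q'_{ij}\in S_-(y_-)\}.$$
The observables $y_+$, $Q^-$ and $Q'_{ji}$ commute, so they have a joint distribution in the vector $\eta_+\otimes\Phi$. By Lemma 5.2, the subspace $\eta_+\otimes L^2(\bar{\mathfrak n})$ lies in the range of the projection $E_+(1_{F_+})$. Hence $y_+\exp(-Q^-)\in F_+$ almost surely.

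By (5.4) and Chebyshev's inequality, outside a set of mass $O(\Lambda^{-2})$ we also have $|Q^-|_\infty\le\Lambda\sigma$ and $|Q_{ji}-Q'_{ji}|\le\Lambda/\sigma$. These three conditions imply $Q'_{ji}\in S_+(y_+)$. The same argument applies to the other sign, so
$$\|(1-\Pi_\pm)(\eta_\pm\otimes\Phi)\|\le C/\Lambda.\tag{5.5}$$

**Step 3: uncertainty.** The observables $y_+,y_-$ commute and act only on $\mathcal H$. Diagonalize them simultaneously. Then $\Pi_+\Pi_-$ acts on each fibre $L^2(\mathbb R)$ as
$$1_{S_+(y_+)}(Q'_{ji})\,1_{S_-(y_-)}(Q'_{ij}).$$
This is a position cutoff times a frequency cutoff, in some order. Its squared Hilbert–Schmidt norm is a constant times $|S_+(y_+)||S_-(y_-)|$. By (5.3),
$$\|\Pi_+\Pi_-\|\le C_\varepsilon\Lambda\sigma^{s+s'-1}.$$
Together with (5.2) and (5.5), this gives
$$|\langle U(a)\xi(Z),\xi(Z')\rangle|\le2\sqrt\varepsilon+2C/\Lambda+C_\varepsilon\Lambda\sigma^{s+s'-1}.$$
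Let $\sigma\to\infty$, then $\Lambda\to\infty$, then $\varepsilon\to0$. ∎

**Corollary 5.3.** Let $\|a\|=1$ and let $Z,Z'$ be $A$-invariant. Suppose that for all $x\in Z$ and $x'\in Z'$ there are $i,j$ with $a_i-a_j=1$, $i\not\sim_xj$ and $i\not\sim_{x'}j$. Then $U(a)\xi(Z)\perp\xi(Z')$.

*Proof.* Partition $Z$ and $Z'$ according to the finitely many possible equivalence relations. Apply Theorem 5.1 with $s=s'=0$ to each pair of pieces. ∎

## 6. Theorem C and the explicit bounds

**Proof of Theorem C.** Apply Theorem 5.1 with $a=\mathbf 1_{\{i\}}$. By (4.3),
$$\mu\{s_{ij}\le s\}+\mu\{s_{ij}\le s'\}\le1\qquad\text{for }s'<1-s .$$
Letting $s'\uparrow1-s$ gives the first assertion. Integrating it over $s\in[0,1]$ gives $1-\int s_{ij}\,d\mu\le\int s_{ij}\,d\mu$. The entropy bound follows from (R2). ∎

From now on $n\ge3$. By (2.1), we must bound $\mu(N)$.

**The bound $1-2^{1-n}$ in Theorem A.** For a nonempty proper subset $S\subset[n]$, let $Z_S$ be the set of $x$ for which $S$ is a union of classes of $\sim_x$. If $x'\in N$, then some $i\in S$ and $j\notin S$ satisfy $i\not\sim_{x'}j$, since otherwise there would be only one class. Corollary 5.3 gives $U(\mathbf 1_S)\xi(Z_S)\perp\xi(N)$. So $\mu(Z_S)\le1-\mu(N)$ by (4.3).

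The sets $Z_S=Z_{[n]\setminus S}$ cover $N$. Hence $\mu(N)\le(2^{n-1}-1)(1-\mu(N))$, which says $\mu(N)\le1-2^{1-n}$.

**The bounds $1/2$, $1/n$ and $\binom n{\lfloor n/2\rfloor}^{-1}$ in Theorem B.** Let $x,x'\in N$. By (R4), all classes of $\sim_x$ and $\sim_{x'}$ have size at most $n/2$. So the two classes of the index $1$ cover at most $n-1$ indices. Corollary 5.3 gives $U(\mathbf 1_{\{1\}})\xi(N)\perp\xi(N)$, and $\mu(N)\le1/2$.

Suppose $n$ is odd, so that all classes have size at most $n/3$. Let $S$ be a nonempty proper subset, and assume that every pair in $S\times([n]\setminus S)$ is related by $\sim_x$ or by $\sim_{x'}$. Fix one such pair $(i,j)$, say with $i\sim_xj$. Then $[n]$ is covered by the $\sim_x$-class of $i$ and the $\sim_{x'}$-classes of $i$ and $j$. These three classes overlap and have size at most $n/3$, which is impossible.

Hence $U(\mathbf 1_S)\xi(N)\perp\xi(N)$ for all such $S$. The $n$ vectors $U(\mathbf 1_{\{1,\dots,r\}})\xi(N)$, $0\le r<n$, are pairwise orthogonal. So $\mu(N)\le1/n$.

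Finally, suppose $n$ is prime, so that all classes are singletons on $N$. If $S\ne S'$ have the same size, then $\|\frac12\mathbf 1_S-\frac12\mathbf 1_{S'}\|=1$. The vectors $U(\frac12\mathbf 1_S)\xi(N)$ with $|S|=\lfloor n/2\rfloor$ are therefore pairwise orthogonal, and (4.3) gives the last bound.

## 7. Large rank

In this section all constants $c,C$ are absolute.

For $x\in Y$, let $D(x)$ be a union of classes of $\sim_x$ of the largest possible size not exceeding $n/2$. We choose it by a fixed rule depending only on $\sim_x$. Then $N=\{x:D(x)\ne\emptyset\}$.

Apply Lemma 4.2 to the level sets of $D$ at the points $\frac12\mathbf 1_S$, $S\subset[n]$. We obtain random sets $D_S\subset[n]$ with
$$\mathbb P(D_S=D)=\mu\{x:D(x)=D\}\qquad(D\ne\emptyset).$$
In particular, the law of $D_S$ does not depend on $S$.

Say that a set *separates* two indices if it contains exactly one of them. Let $\mathcal A_{ij}$ be the event that $D_S$ separates $i$ and $j$ for some $S$ with $i\in S$ and $j\notin S$.

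If $i\in S\setminus S'$ and $j\in S'\setminus S$, then $a=\frac12\mathbf 1_S-\frac12\mathbf 1_{S'}$ satisfies $\|a\|=a_i-a_j=1$. Theorem 5.1 and Lemma 4.2 therefore give $\mathbb P(\mathcal A_{ij}\cap\mathcal A_{ji})=0$.

So, almost surely, we can orient each pair in such a way that $i\to j$ only if $\mathcal A_{ij}$ does not occur. This defines a random tournament on $[n]$ with the following property, for all $S$ simultaneously:
$$i\to j,\quad i\in S,\quad j\notin S\qquad\Longrightarrow\qquad D_S\text{ does not separate $i$ and }j.\tag{7.1}$$

We shall use the fact that any set of $m\geq1$ vertices of a tournament contains a vertex with at least $(m-1)/2$ out-neighbours in that set.

**Proposition 7.1.** For every integer $\ell\ge1$, we have $\mu\{x:|D(x)|\ge16\ell\}\le n^22^{-\ell}$.

*Proof.* Choose $S\subset[n]$ uniformly, independently of the tournament and of the family $(D_{S'})_{S'}$. Let $\mathcal G$ be the event that every pair of vertices with at least $\ell$ common out-neighbours has a common out-neighbour outside $S$. Its complement has probability at most $\binom n22^{-\ell}$.

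Put $P=S\cap D_S$ and $P'=S\setminus D_S$. By (7.1), vertices $i\in P$ and $i'\in P'$ have no common out-neighbour outside $S$. On $\mathcal G$ they therefore have fewer than $\ell$ common out-neighbours.

If $i\in P$ had at least $2\ell$ out-neighbours in $P'$, one of them would have at least $\ell$ out-neighbours among the others. This is impossible on $\mathcal G$. The same holds with $P$ and $P'$ exchanged. Counting the edges between $P$ and $P'$ gives
$$|P||P'|\le(2\ell-1)(|P|+|P'|).$$
Hence $\min(|P|,|P'|)<4\ell$ on $\mathcal G$.

On the other hand, the conditional law of $D_S$ given $S$ does not depend on $S$. So $D_S$ and $S$ are independent. Condition on a value of $D_S$ with $16\ell\le|D_S|\le n/2$. By Hoeffding's inequality, $\min(|P|,|P'|)\ge4\ell$ with conditional probability at least $1-2e^{-2\ell}>1/2$. Therefore
$$\tfrac12\,\mathbb P(|D_S|\ge16\ell)\le\tbinom n22^{-\ell}.\qquad∎$$

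**End of the proof of Theorem B.** If $\sim_x$ has $r\ge2$ classes of equal size, then $|D(x)|=\lfloor r/2\rfloor n/r\ge n/3$. Apply Proposition 7.1 with $\ell=\lfloor n/48\rfloor$. When $\ell=0$ the bound is trivial. ∎

For a general lattice, $D(x)$ can be small. This happens, for example, on closed orbits of $GL_{n-1}(\mathbb R)$, which are the obstruction met in [AS].

**Proposition 7.2.** For every integer $\kappa\ge1$,
$$\mu\{x:1\le|D(x)|<\kappa\}\le C\kappa^2/n+2ne^{-\kappa/4}.$$

*Proof.* Put
$$Z_i=\{x:1\le|D(x)|<\kappa,\ \min D(x)=i\},\qquad w_i=\mu(Z_i),\qquad u=\sum_iw_i .$$
For each $i$, sample a set $S\ni i$ as follows. Choose $\tau$ uniformly in $[1/4,3/4]$, and then include each $j\ne i$ independently with probability $\tau$. Let $\mathsf X_i$ be the average, over this choice of $S$, of the indicator of the event $Z_i^{\mathbf 1_S/2}$. It is a random variable on the probability space of Lemma 4.2, and $\mathbb E\,\mathsf X_i=w_i$.

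**Step 1: few of the $\mathsf X_i$ matter.** On the event $Z_i^{\mathbf 1_S/2}$ we have $i\in S\cap D_S$. By (7.1), every out-neighbour of $i$ outside $S$ lies in $D_S$. So there are fewer than $\kappa$ of them.

If $i$ has out-degree at least $8\kappa$, Hoeffding's inequality therefore gives $\mathsf X_i\le e^{-\kappa/4}$. Fewer than $16\kappa$ vertices have out-degree less than $8\kappa$. By Cauchy–Schwarz and Jensen,
$$u\le\Big(16\kappa\sum_i\mathbb E\,\mathsf X_i^2\Big)^{1/2}+ne^{-\kappa/4}.\tag{7.2}$$
We shall prove
$$\mathbb E\,\mathsf X_i^2\le C\kappa w_i/n.\tag{7.3}$$
Inserting this in (7.2) gives $u\le(C\kappa^2u/n)^{1/2}+ne^{-\kappa/4}$, which implies the proposition.

**Step 2: a spectral formula.** Fix $i$ and put $m=n-1$. Let $\varsigma$ be the joint spectral measure of the commuting unitaries $U(\frac12\mathbf 1_{\{j\}})$, $j\ne i$, in the vector $\xi(Z_i)$. It is a measure on $(-\pi,\pi]^m$, and the $j$-th unitary corresponds to $e^{\mathrm i\theta_j}$. By Lemma 4.2,
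$$\mathbb E\,\mathsf X_i^2=\int|g|^2\,d\varsigma,\qquad g(\theta)=2\int_{1/4}^{3/4}\prod_{j\ne i}(1-\tau+\tau e^{\mathrm i\theta_j})\,d\tau .$$
Put $\Theta=\sum_j\theta_j$, $|\theta|^2=\sum_j\theta_j^2$ and $\varrho(\theta)=\max(1,|\theta|^2,|\Theta|)$.

The integrand defining $g$ equals $e^{\mathrm i\tau\Theta}\prod_j\gamma_j(\tau)$, where $\gamma_j(\tau)=e^{-\mathrm i\tau\theta_j}(1-\tau+\tau e^{\mathrm i\theta_j})$. On $[1/4,3/4]$ we have $|\gamma_j|\le e^{-c\theta_j^2}$ and $|\gamma_j'|\le C\theta_j^2$. Hence $|g|\le e^{-c|\theta|^2}$, and
$$\Big|\frac d{d\tau}\prod_j\gamma_j\Big|\le C|\theta|^2e^{-c|\theta|^2}\le C .$$
Integration by parts gives $|g|\le C/|\Theta|$. Altogether,
$$|g(\theta)|\le C/\varrho(\theta).\tag{7.4}$$

**Step 3: little spectral mass at low frequency.** Let $J\subset[n]\setminus\{i\}$ with $|J|\ge2\kappa$. For $x,x'\in Z_i$, some $j\in J$ lies outside $D(x)\cup D(x')$, so it is related to $i$ by neither $\sim_x$ nor $\sim_{x'}$. Corollary 5.3 gives
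$$U(\mathbf 1_J)\xi(Z_i)\perp\xi(Z_i).\tag{7.5}$$

Let $t\ge1$ and $L=\lfloor m/(64\kappa t)\rfloor+1$. Order $[n]\setminus\{i\}$ uniformly at random. For $0\le r<L$, let $J_r$ consist of the first $2\kappa r$ elements, and put $\Theta_r=\sum_{j\in J_r}\theta_j$. By (7.5), the vectors $U(\mathbf 1_{J_r})\xi(Z_i)$ are pairwise orthogonal. So for every ordering,
$$\int\Big|\sum_{r<L}e^{2\mathrm i\Theta_r}\Big|^2d\varsigma=Lw_i.\tag{7.6}$$

Suppose $\varrho(\theta)\le t$, and put $\beta=|J_r|/m\le1/(32t)$. Averaging over orderings gives
$$\mathbb E_{\rm ord}\,\Theta_r^2\le\beta|\theta|^2+\beta^2\Theta^2\le\tfrac1{16}.$$
Thus $\mathbb E_{\rm ord}\cos2\Theta_r\ge1/2$ for each $r$. The integrand in (7.6) therefore has average at least $L^2/4$ at such $\theta$. It follows that
$$\varsigma\{\varrho\le t\}\le4w_i/L\le256\,\kappa t\,w_i/m .$$
Combining this with (7.4), we obtain
$$\int|g|^2\,d\varsigma\le C\sum_{q\ge0}4^{-q}\,\varsigma\{\varrho\le2^{q+1}\}\le C\kappa w_i/n .$$
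This is (7.3). ∎

**End of the proof of Theorem A.** Take $\ell=\lceil3\log_2n\rceil$ and $\kappa=16\ell$. Propositions 7.1 and 7.2 give
$$\mu(N)\le n^22^{-\ell}+C\kappa^2/n+2ne^{-4\ell}\le C(\log n)^2/n .\qquad∎$$

## References

[AN] N. Anantharaman, S. Nonnenmacher, *Half-delocalization of eigenfunctions for the Laplacian on an Anosov manifold*, Ann. Inst. Fourier 57 (2007).

[AS] N. Anantharaman, L. Silberman, *A Haar component for quantum limits on locally symmetric spaces*, Israel J. Math. 195 (2013); arXiv:1009.4927.

[B] S. Brooks, *On the entropy of quantum limits for 2-dimensional cat maps*, Comm. Math. Phys. 293 (2010).

[EK] M. Einsiedler, A. Katok, *Invariant measures on G/Γ for split simple Lie groups*, Comm. Pure Appl. Math. 56 (2003).

[EKL] M. Einsiedler, A. Katok, E. Lindenstrauss, *Invariant measures and the set of exceptions to Littlewood's conjecture*, Ann. of Math. 164 (2006).

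[EL] M. Einsiedler, E. Lindenstrauss, *Diagonal actions on locally homogeneous spaces*, Clay Math. Proc. 10 (2010).

[FN] F. Faure, S. Nonnenmacher, *On the maximal scarring for quantum cat map eigenstates*, Comm. Math. Phys. 245 (2004).

[FT] F. Faure, M. Tsujii, *Prequantum transfer operator for symplectic Anosov diffeomorphism*, Astérisque 375 (2015).

[HHS] S. Hansen, J. Hilgert, M. Schröder, *Patterson–Sullivan distributions in higher rank*, Math. Z. 272 (2012).

[LW] E. Lindenstrauss, B. Weiss, *On sets invariant under the action of the diagonal group*, Ergodic Theory Dynam. Systems 21 (2001).

[NV] P. Nelson, A. Venkatesh, *The orbit method and analysis of automorphic forms*, Acta Math. 226 (2021).

[RW] G. Rivière, L. Wolf, *On the Lebesgue component of semiclassical measures for abelian quantum actions*, arXiv:2505.16472.

[SV1] L. Silberman, A. Venkatesh, *On quantum unique ergodicity for locally symmetric spaces*, Geom. Funct. Anal. 17 (2007).

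[SV2] L. Silberman, A. Venkatesh, *Entropy bounds and quantum unique ergodicity for Hecke eigenfunctions on division algebras*, Contemp. Math. 739 (2019).
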